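# Extension of Hermitian holomorphic vector bundles across analytic sets: the sharp exponent and a one-sided criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Hermitian holomorphic vector bundle with locally $L^2$ curvature extends as a reflexive coherent sheaf across any analytic set, including a singular hypersurface. No initial extension is needed. In the Thullen setting it is enough that the negative part of the second Chern character form be integrable. This gives Thullen extension for Griffiths semipositive bundles. The exponent $2$ is sharp: the Thullen theorem stated by Siu for all $p>1$ fails for $p<2$.

## 1. Results

Let $X$ be a complex manifold of dimension $n\ge2$ and $Y\subset X$ a nowhere dense closed analytic set. Let $(E,h)$ be a Hermitian holomorphic bundle of rank $r$ on $X\setminus Y$, with curvature $\Theta$. In the *Thullen setting*, $(E,h)$ is given and smooth on $(X\setminus Y)\cup G$, where $G$ is open and meets every $(n-1)$-dimensional irreducible component of $Y$.

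**Previous results.**

- Bando [Ba] and Bando–Siu [BS] proved extension with $L^2$ curvature in codimension at least two.
- Biquard [Bi] proved extension across a smooth curve in a surface with $L^p$ curvature, $p>2$. In real dimension four, Sibner–Sibner [SS] classified singular connections with $L^2$ curvature by their limit holonomy.
- Delécluse–Ivashkovych [DI] proved Thullen extension across smooth hypersurfaces for Nakano semipositive bundles, following work of Shiffman [Sh1] and an announcement of Siu [S1].
- Siu [S3, (1.1)] states Thullen extension across a smooth hypersurface when $|\Theta|\in L^p_{\rm loc}(X)$ for some $p>1$.

The last statement needs a correction.

**Proposition 1.** *There are bundles in the Thullen setting, with $n=2$, $Y$ smooth and connected, and $|\Theta|\in L^p_{\rm loc}(X)$ for all $p<2$, that have no coherent extension.*

In the remaining range $p\ge2$ we strengthen Siu's extension statement in two ways. The first removes both the set $G$ and the smoothness of $Y$.

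**Theorem A.** *If $|\Theta|\in L^2_{\rm loc}(X)$, then $E$ extends to a reflexive coherent sheaf on $X$. This sheaf agrees with any smooth extension of $(E,h)$ over an open set.*

The second replaces the bound on the curvature tensor by a one-sided bound on $\mathrm{ch}_2(E,h)=-\frac1{8\pi^2}\operatorname{tr}\Theta^2$:

**(C)** There is $\psi\in L^1_{\rm loc}(X)$ such that $\operatorname{tr}(\Theta\wedge\Theta)|_P\le\psi(x)\,\mathrm{vol}_P$ for every $x\notin Y$ and every complex $2$-plane $P\subset T_xX$.

Here volumes refer to any smooth Hermitian metric on $X$. Locally $L^2$ curvature implies (C).

**Theorem B.** *In the Thullen setting, with $Y$ arbitrary, (C) implies that $E$ extends to a reflexive coherent sheaf on $X$.*

When $\operatorname{codim}Y\ge2$ one may take $G=\emptyset$. Thus Theorem B also strengthens the Bando–Siu theorem for analytic sets.

**Corollary.** *In the Thullen setting, with $Y$ arbitrary, every Griffiths semipositive or Griffiths seminegative bundle extends to a reflexive coherent sheaf.*

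*Proof.* The mean of $\langle i\Theta v,v\rangle^2$ over unit vectors $v$ is $\big(\operatorname{tr}(i\Theta)^2+(\operatorname{tr}i\Theta)^2\big)/(r(r+1))$. This form and $(\operatorname{tr}i\Theta)^2$ are therefore nonnegative on $2$-planes. The curvature $\Theta'$ of $E\otimes\det E$ satisfies $\operatorname{tr}(i\Theta')^2=\operatorname{tr}(i\Theta)^2+(r+2)(\operatorname{tr}i\Theta)^2$. So $E\otimes\det E$ and $\det E$ satisfy (C) with $\psi=0$. Both extend, the second as a line bundle. ∎

**The extension.** Call a function $u\ge0$ *negligible* near a point of a smooth hypersurface $\{z=0\}$ if, for some neighbourhood $V$ of that point,
$$\int_{V\cap\{|z|<\rho\}}u=o\big(\rho^2\log(1/\rho)\big).$$
Let $\mathcal F(V)$ consist of the holomorphic sections $v$ of $E$ on $V\setminus Y$ such that $\log^+|v|_h$ is negligible near almost every point of the $(n-1)$-dimensional part of $V\cap Y$. We use the same definition when $n=1$. By Hartogs' theorem, sections of $\mathcal F$ extend uniquely across analytic sets of codimension two.

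In both theorems the extension is $\mathcal F$. This description replaces the one by $L^2$ sections in [S3].

**Sources of the method.** We combine Donaldson's functional and Dirichlet problem [D1, D2] with the loop group description of framed bundles [At, PS]. The test functions in Lemma 4 are in the spirit of Oka's inequality [FS]. The averaging in §6 is suggested by the formula for the parabolic Chern character [IS]. We use $L^2$ extension as in the theory of acceptable bundles [Mo], and separate meromorphy as in [UY].

**Conventions.** $D_R$ is the disc of radius $R$, $D=D_1$, and a star removes the origin. Put $\Delta_z=\partial_z\partial_{\bar z}$ and $t=\log(1/|z|)$. Write $\langle u\rangle_t$ for the mean of $u$ on $|z|=e^{-t}$. Matrix norms are Hilbert–Schmidt. We use Grauert's theorem that holomorphic bundles on the product of a planar domain and a polydisc are trivial.

## 2. Proof of Proposition 1

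**A local example.** Let $X=D^2$, $Y=\{z=0\}$ and $\ell(w)=\exp(1/(w-0.9))$. Choose real functions $\phi\in C_c^\infty(D_{0.4})$ and $\chi\in C_c^\infty(D_{0.8})$ with $\phi=1$ on $D_{0.2}$ and $\chi=1$ on $D_{0.6}$. On the trivial bundle over $D^*\times D$ with basis $e_1,e_2$, declare
$$e_1,\qquad |z|^{-\phi(w)}\big(e_2+\chi(w)\ell(w)e_1\big)$$
orthonormal. Extend $(E,h)$ over $G=D\times D_{0.2}$ by the orthonormal holomorphic frame $e_1,\ z^{-1}(e_2+\ell e_1)$.

For $|w|<0.6$ the bundle splits orthogonally, and its only curvature is $-\partial\bar\partial(\phi\log|z|^2)=O(1/|z|)$. For $|w|>0.4$ the metric is smooth and independent of $z$. Hence $|\Theta|\in L^p_{\rm loc}$ for all $p<2$.

The double dual of a coherent extension would be a trivial bundle on $D^2$. The sections $e_1,e_2$ are holomorphic on $(X\setminus Y)\cup G$, so they would extend to $D^2$ by Hartogs' theorem. On $Y\cap G$ we have $e_1\ne0$ and $e_2=-\ell e_1$. Then $\ell$ would be meromorphic on $D$, which is false.

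**A line bundle.** Let $X=D\times(\mathbb C/\mathbb Z)$ and $Y=\{z=0\}$. Define $E$ by $(z,w,v)\sim(z,w+1,v/z)$, with norm $|z|^{\phi(\operatorname{Re}w)}|v|$. Here $\phi$ is smooth, $\phi(x+1)=\phi(x)+1$, and $\phi=0$ near $0$.

The Hermitian bundle extends smoothly near $\operatorname{Re}w=0$, and again $|\Theta|=O(1/|z|)$. It has degree $\pm1$ on the torus $\{|z|=\frac12\}\times\mathbb R/\mathbb Z$, which bounds in $X$. So even $E|_{X\setminus Y}$ has no coherent extension. ∎

The gap in [S3] is in (3.2). The Cauchy formula there holds for fixed $z_2,\dots,z_n$, but the potential estimate is applied to an operator that integrates over all variables. That step is used for every $p$, and we use no result of [S3].

## 3. Energy on discs

### 3.1. Donaldson's functional

Write $\Theta=\sum F_{j\bar k}\,dz_j\wedge d\bar z_k$. In two variables,
$$\operatorname{tr}\Theta^2=8q\,dV,\qquad q=|F_{z\bar w}|^2-\operatorname{tr}(F_{z\bar z}F_{w\bar w}),$$
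so (C) means that $q_+$ is locally integrable. For a path of metrics $h_u$, the Bott–Chern formula [D1] is
$$\operatorname{tr}\Theta_1^2-\operatorname{tr}\Theta_0^2=2\bar\partial\partial R,\qquad R=\int_0^1\operatorname{tr}(h_u^{-1}\dot h_u\Theta_u)\,du.\tag{1}$$

If $h=ke^s$, then $d(k,h)=|s|$ is the usual pointwise distance between metrics. Suppose $k$ is flat. In local $k$-orthonormal holomorphic frames set
$$T(k,h)=i\int_0^1(1-u)\operatorname{tr}\big(e^{-us}\,\partial s\,e^{us}\wedge\bar\partial s\big)\,du=i\sum T_{j\bar k}\,dz_j\wedge d\bar z_k .$$
This form is semipositive. It differs from $iR$, for the path $ke^{us}$, by a $\bar\partial$-exact form. Therefore
$$i\partial\bar\partial T=\tfrac12\operatorname{tr}\Theta^2.\tag{2}$$
In an eigenbasis of $s$, with eigenvalues $s_i$,
$$T_{z\bar z}=\sum_{i,j}\Psi(s_j-s_i)\,|(\partial_zs)_{ij}|^2\ \ge\ \tfrac18\big|\nabla_z|s|\big|^2,\qquad \Psi(x)=\frac{e^x-1-x}{x^2}.\tag{3}$$
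Differentiating $\frac12\partial_z|s|^2=\operatorname{tr}(se^{-s}\partial_ze^s)$ gives
$$\tfrac12\Delta_z|s|^2=\int_0^1|e^{-us/2}(\partial_zs)e^{us/2}|^2du-\operatorname{tr}(sF_{z\bar z}).$$
The integral dominates both $T_{z\bar z}$ and $|\partial_z|s||^2$. Hence
$$\Delta_z|s|\ge-|F_{z\bar z}|,\qquad T_{z\bar z}\le\tfrac12\Delta_z|s|^2+|s|\,|F_{z\bar z}|.\tag{4}$$

On a planar domain, Donaldson's functional is $J(k,h)=\int T_{z\bar z}\,dA$. For variations fixed on the boundary, its first variation is ([D1], [Si1, §5])
$$\frac d{du}J(k,h_u)=\int\operatorname{tr}\big(h_u^{-1}\dot h_uF_{z\bar z}(h_u)\big)\,dA.\tag{5}$$
In particular, if $h$ and $h'$ agree on the boundary, then $J(k,h)-J(k,h')$ does not depend on $k$.

A smooth metric $h$ on a closed disc has a unique *flat filling* $h_0=g^*g$. Here $g$ is holomorphic and invertible, and $h_0=h$ on the boundary. The filling is smooth up to the boundary and in parameters [PS, Theorem 8.1.1].

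Put $M(h)=J(h_0,h)$. By (5), $M(h)=J(k,h)-J(k,h_0)\le J(k,h)$ for every flat $k$ on the disc. Together with (3), this gives, for disjoint subdiscs $B_j$,
$$M(h)\ge\tfrac18\int|\nabla d(h_0,h)|^2dA,\qquad M(h)\ge\sum_jM(h|_{B_j}).\tag{6}$$

### 3.2. Families

Let $(E,h)$ be smooth on $\bar D_z\times A$, where $A$ is a disc or punctured disc with coordinate $a$. Fill each $z$-disc. This gives a metric $h_0$ on the family, with curvature $F^0$, and a function $M(a)$. Write
$$h=h_0e^\sigma,\qquad \mathcal E(a)=\int_D|F^0_{z\bar a}|^2dA.$$
Then
$$\Delta_aM+\mathcal E=\int_Dq(h)\,dA-\frac14\int_{\partial D}\operatorname{tr}\big(\partial_\nu\sigma\,F_{a\bar a}(h)\big)\,|dz|.\tag{7}$$
To prove this, apply (1) to $h_0e^{u\sigma}$:
$$q(h)-q(h_0)=\Delta_aR_{z\bar z}+\Delta_zR_{a\bar a}-\partial_z\partial_{\bar a}R_{a\bar z}-\partial_a\partial_{\bar z}R_{z\bar a}.$$
Integrate over $D$. We have $q(h_0)=|F^0_{z\bar a}|^2$, and $\int R_{z\bar z}\,dA=M$ by (5). The mixed terms integrate to zero because the coefficients of $R$ vanish on $\partial D\times A$. On that set $F_{a\bar a}$ is independent of $u$, which gives the boundary term in (7).

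A *framing* is a holomorphic frame $\mathbf u$ near $|z|=1$. It glues $E$ to the trivial bundle on $|z|>1$, giving bundles $E_a$ on $\mathbb P^1$. If $E_a$ is trivial, it has a unique global frame $\Phi(\cdot,a)$ equal to $\mathbf u$ at $\infty$. For $|z|\ge1$ we regard $\Phi$ as a matrix with $\Phi(\infty,a)=I$.

Split $L^2(S^1,\mathbb C^r)=H_+\oplus H_-$ into nonnegative and negative powers, with projections $P_\pm$. The boundary values of holomorphic sections on $D\times\{a\}$ form the space $H_a=\phi(\cdot,a)H_+$, where $\phi$ is the matrix of a holomorphic frame on $\bar D\times A$ relative to $\mathbf u$.

We recall the following from [PS, Chapters 7–8]. The bundle $E_a$ is trivial exactly when $H_a$ is the graph of a Hilbert–Schmidt operator $\Gamma_a:H_+\to H_-$. The Plücker embedding is holomorphic, so $a\mapsto H_a$ lifts to a holomorphic map $\Omega:A\to\ell^2\setminus\{0\}$. Assume that some $E_a$ is trivial. Then off a discrete set,
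$$\Omega=\tau\cdot(\text{all finite minors of }\Gamma),\qquad\|\Omega\|^2=|\tau|^2\det(1+\Gamma^*\Gamma).$$
The empty minor is $1$, and $\tau$ vanishes exactly where $E_a$ is nontrivial. The columns of $\Phi$ are $\mathbf u_i+\Gamma\mathbf u_i$. Thus $\tau\Phi$ is holomorphic on $\{1<|z|\le\infty\}\times A$.

**Lemma 2.** *If the framing is orthonormal, then $\Delta_aM+\mathcal E=\int_Dq\,dA$. If also some $E_a$ is trivial, then $\mathcal E=\pi\Delta_a\log\|\Omega\|^2$.*

*Proof.* The first assertion is (7), since the curvature vanishes on the boundary.

As for finite Grassmannians, $\Delta_a\log\det(1+\Gamma^*\Gamma)$ is the squared Hilbert–Schmidt norm of the derivative $H_a\to H_a^\perp$. On the circle $h=\phi^*\phi=g^*g$. The unitary loop $\phi g^{-1}$ identifies that derivative with $f\mapsto P_-(\xi f)$ on $H_+$, where
$$\xi=g\phi^{-1}(\partial_a\phi)g^{-1}=g\,(h_0^{-1}\partial_ah_0)\,g^{-1}=(g^*)^{-1}\partial_a(g^*)+(\partial_ag)g^{-1}.$$
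The last expression is harmonic in $z\in D$, and $\partial_{\bar z}\xi=-gF^0_{a\bar z}g^{-1}$. In terms of Fourier coefficients, the squared norm is therefore
$$\sum_{m>0}m|\xi_{-m}|^2=\frac1\pi\int_D|\partial_{\bar z}\xi|^2dA=\mathcal E/\pi .$$
The identity extends over the zeros of $\tau$ by continuity. ∎

### 3.3. Two facts from potential theory

**(P1)** Let $u\ge0$ be continuous on $\bar D^*$, with $\Delta u\ge-f$ for some $0\le f\in L^2(D)$. If $\liminf_{t\to\infty}\langle u\rangle_t/t=0$, then $u\le\max_{\partial D}u+C\|f\|_2$.

To see this, add the bounded Green potential of $f$. The sum is nonnegative and subharmonic. Its circle means are convex in $t$ and sublinear along a sequence, hence bounded. So the sum is bounded, and the maximum principle applies.

**(P2)** Let $U,\mathcal E\ge0$ be locally integrable on $D^*$, with $\Delta U+\mathcal E\le\mu$ and $\mu\in L^1(D)$. Then $\mathcal E$ is integrable near $0$, and $\langle U\rangle_t=O(t)$.

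To see this, take circle means. The derivative of $\langle U\rangle_t$ is bounded above for large $t$. It would tend to $-\infty$ if $\mathcal E$ were not integrable, contradicting $U\ge0$.

## 4. Tame points

Suppose that locally $Y=\{z=0\}$ in coordinates $(z,w)\in\bar D\times W$. A *model* is a holomorphic frame $e_1,\dots,e_r$ off $Y$ together with weights $\alpha_i\in[0,1)$. It defines the flat metric $k=\operatorname{diag}(|z|^{2\alpha_i})$. A smooth point of $Y$ is *tame* if $T(k,h)$ is integrable near it for some model. A change of the defining function $z$ can be absorbed in the frame.

A *cutoff* is a smooth function $\chi(|z|)\in[0,1]$ that vanishes near $0$ and equals $1$ for $|z|\ge\frac12$. For $h=ke^s$ put $h^\chi=ke^{\chi s}$. We use the sequence $\chi_j=\chi_*(t/j)$, where $\chi_*=1$ on $(-\infty,1]$ and $\chi_*=0$ on $[2,\infty)$. Note that $\int|\Delta\chi_j|\,dA\to0$.

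For $0\le\gamma\le1$, let $\mathcal F_\gamma$ be the sheaf $\mathcal F$ formed with the metric $|z|^{-2\gamma}h$.

**Lemma 3.** *Near a tame point the following hold.*

1. *$\mathcal F$ is free on $e_1,\dots,e_r$. The same is true of the sheaf formed on almost every disc $w=\mathrm{const}$.*
2. *On each such disc with $J(k,h)<\infty$, we have $J(k,h^{\chi_j})\to J(k,h)$.*
3. *The weights, and the flag $\mathcal F_\gamma/z\mathcal F=\operatorname{span}\{e_i:\alpha_i\ge\gamma\}$ of $\mathcal F|_Y$, are intrinsic. Every frame of $\mathcal F$ compatible with this flag gives a model $k'$ with $T(k',h)$ locally integrable.*

*Proof.* (1) By (3) and Cauchy–Schwarz in $t$, on a disc of finite energy,
$$\langle|s|^2\rangle_t\le C\big(1+tJ(k,h)\big),\qquad\langle|s|^2\rangle_t=o(t).\tag{8}$$
So $d(k,h)$ is negligible, both in all variables and on almost every disc. This is all we need. It shows first that $e_i\in\mathcal F$.

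Conversely, let $\sum f_ie_i\in\mathcal F$, and let $c(w)z^m$, $m<0$, be a Laurent term of $f_i$. The function $u=\log^+(|z|^{\alpha_i}|f_i|)$ is subharmonic in $z\neq0$, so
$$\log^+\big(|c(w)|\rho^{m+\alpha_i}\big)\le\max_{|z|=\rho}u\le C\rho^{-2}\int_{|z|<2\rho}u\,dA.$$
Integrate in $w$ near a point where $u$ is negligible. Since $m+\alpha_i<0$, we get $c=0$.

(2) For $0\le\chi\le1$ we have $\chi^2\Psi(\chi x)\le\Psi(x)$. By (3),
$$T_{z\bar z}(k,h^\chi)^{1/2}\le T_{z\bar z}(k,h)^{1/2}+|\partial_z\chi|\,|s|.$$
For $\chi=\chi_j$ the last term tends to zero in $L^2$, by (8). Fatou's lemma gives the opposite inequality.

(3) Part (1), applied to $|z|^{-2\gamma}h$, shows that $\mathcal F_\gamma$ has basis $e_i$ for $\alpha_i\ge\gamma$ and $ze_i$ for $\alpha_i<\gamma$. This proves the first assertion.

For a compatible frame, $d(k',k)$ is locally bounded, since the weights differ by less than $1$. Integrating (4) against $\chi_j$ shows that $J(k',k)$ is locally bounded in $w$. By (5), $c(w)=J(k',h^\chi)-J(k,h^\chi)$ is independent of $\chi$, and it is locally bounded. Part (2) and Fatou's lemma give $J(k',h)\le J(k,h)+c(w)$.

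Apply this to $n$ families of parallel discs transverse to $Y$, with independent directions. Since $T\ge0$, all its coefficients are locally integrable. ∎

Wherever $(E,h)$ extends smoothly, a holomorphic frame with weights zero is a tame model. So $\mathcal F=\mathcal O(E)$ there, using Hartogs' theorem in codimension two. In particular, we may locally enlarge $Y$ to a hypersurface without changing $\mathcal F$.

**Lemma 4.** *Assume (C). Let $k$ be a model on $\bar D^*\times W$, with $W$ connected. Suppose $T=T(k,h)$ is integrable near one point of $\{0\}\times W$.*

1. *$T$ is integrable near every point of $\{0\}\times W$.*
2. *If $n=2$ and $\chi$ is a cutoff, then in the sense of distributions*
$$\Delta_w\big(J(k,h)-J(k,h^\chi)\big)\le\int_D\big(q_+(h)-q(h^\chi)\big)\,dA.$$

*Proof.* (1) First let $n=2$ and $\bar D\subset W$, with $T_{z\bar z}$ integrable on $D\times D_\epsilon$. Choose a smooth $g(w)$ equal to $\log(1/|w|)$ for $|w|\ge\epsilon$. Choose $0\le\kappa\in C_c^\infty(D)$ equal to $1$ near $0$. For $0<\delta<1$ put $v=g-\delta t$.

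The function $\kappa(z)v_+^3$ is $C^2$ and has compact support off $Y$. Test (2) against it. Since $\partial\bar\partial v=\partial\bar\partial g$, we obtain
$$\int\kappa\,v_+\,T\wedge i\partial v\wedge\bar\partial v\le C\Big(\int_{D^2}q_++\int_{D\times D_\epsilon}T_{z\bar z}+\int_{\operatorname{supp}d\kappa\times D}|T|\Big),$$
with $C$ independent of $\delta$. Let $\delta\to0$. By Fatou's lemma, $T_{z\bar z}$ is integrable near every point of $\{0\}\times D$.

In any dimension, integrate this estimate over the remaining variables. Applying it also after small linear changes $w\mapsto w+zc$ controls $T$ in $n$ independent directions. So integrability propagates along discs in $W$, and connectedness finishes the proof.

(2) Let $T'=T(k,h^\chi)$, let $0\le\rho\in C_c^\infty(W)$, and put $v=\rho-\delta t$. Choose a smooth convex function $\theta$ with $\theta=0$ on $(-\infty,0]$, $\theta'=1$ on $[\epsilon,\infty)$, and $\theta''\le C/\epsilon$.

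The form $T-T'$ vanishes near $|z|=1$, so we can test (2) for this difference against $\theta(v)$. Discard the nonnegative term $\theta''(v)T\wedge i\partial v\wedge\bar\partial v$, replace $q(h)$ by $q_+(h)$, and let $\delta\to0$. This gives
$$\int\theta'(\rho)(T-T')_{z\bar z}\,\Delta_w\rho\le\int\theta(\rho)\big(q_+(h)-q(h^\chi)\big)+\int\theta''(\rho)|\partial_w\rho|^2T'_{z\bar z}.$$
Since $|d\rho|^2\le C\rho$, the last term tends to zero with $\epsilon$. Also $\Delta\rho=0$ almost everywhere on $\{\rho=0\}$. Letting $\epsilon\to0$ proves (2). ∎

## 5. A criterion for coherence

Let $Y$ be a hypersurface, and fix coordinates centred at $p\in Y$. A *box* is a small neighbourhood $\bar D_z\times W$, in linearly changed coordinates, in which $Y$ is the zero set of a reduced Weierstrass polynomial $f(z,w)$ with roots in $D_{1/4}$. Here $W$ is a polydisc, which we may shrink. Any line through $p$ not contained in $Y$ can serve as the $z$-axis.

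Let $E_w$ be the sheaf $\mathcal F$ formed on the disc over $w$. Consider the property:

**(S)** $E_w$ is locally free for almost every $w$. A local holomorphic section of $E$ off $Y$ lies in $\mathcal F$ if and only if its restriction lies in $E_w$ for almost every $w$.

By Lemma 3(1) and Laurent expansion, (S) holds if almost every point of $Y$ is tame.

A framing on $\{\frac12<|z|\le1\}\times W$ makes each locally free $E_w$ a bundle on $\mathbb P^1$. It defines $\Phi(\cdot,w)$ whenever that bundle is trivial.

**Lemma 5.** *Suppose every small box at $p$ satisfies (S) and has a framing with the following property: almost all $E_w$ are trivial, and $\Phi$ agrees almost everywhere with a meromorphic matrix on $\{1<|z|\le\infty\}\times W$. Then $\mathcal F$ is coherent and reflexive near $p$.*

*Proof.* On almost every vertical disc, $\Phi^{\pm1}$ have no poles. Their polar divisors are therefore pulled back from $W$. Choose a holomorphic $\tau(w)\not\equiv0$ such that $A=\tau\Phi$ and $B=\tau\Phi^{-1}$ are holomorphic.

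Hartogs' lemma says that a holomorphic function on $D_\epsilon\times W$ extends to $D\times W$ if it extends to $D$ for almost every $w$. Apply it along chains of discs in the connected fibres of $(\mathbb P^1\times W)\setminus Y$. It extends $A$ and $B$ to holomorphic maps $\mathcal O^r\to E$ and $E\to\mathcal O^r$ off $Y$.

A holomorphic function off $Y$ that extends on almost every vertical disc extends across $Y$, by Laurent expansion and Hartogs' theorem. So (S) gives maps $A:\mathcal O^r\to\mathcal F$ and $B:\mathcal F\to\mathcal O^r$. Both composites equal $\tau^2$. Thus $B$ is injective, and $A$ is an isomorphism off $\{\tau=0\}$.

Choose a second box whose $z$-axis is not contained in $Y\cup\{\tau=0\}$. It gives $A'$ and $\tau'$. Every component of $\{\tau'=0\}$ through $p$ contains that axis. Hence $Z=\{\tau=\tau'=0\}$ has codimension at least two near $p$.

Let $\mathcal L\subset\mathcal O^r$ be the coherent sheaf generated by the columns of $BA$ and $BA'$. Off $Z$, the sheaf $\mathcal F$ is locally free and isomorphic to $\mathcal L$. Sections of both $\mathcal F$ and $\mathcal L^{**}$ extend uniquely across $Z$. Therefore $\mathcal F\cong\mathcal L^{**}$. ∎

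## 6. Removing the exceptional points

**Proposition 6.** *Let $n=2$ and assume (C). If all but countably many points of the curve $Y$ are tame, then $\mathcal F$ is locally free.*

*Proof.* In Steps 1–3 we assume that every point of $Y\setminus\{p\}$ near $p$ is tame, and prove local freeness at $p$.

Take a box at $p$. Then $\mathcal F$ is a vector bundle on $\bar D\times W^*$. Multiply the framing by a matrix function of $z$ so that some $E_w$, $w\neq0$, is trivial. Alter $h$ in $|z|>\frac12$ so that the framing is orthonormal near $|z|=1$.

It suffices to prove that the function $\mathcal E$ of this family is integrable near $w=0$. For then, by Lemma 2, $\log\|\Omega\|^2$ is a logarithmic potential, bounded above, plus a harmonic function on a punctured disc. After multiplication by a nowhere zero holomorphic function on that punctured disc, $\Omega$ is bounded and extends over $0$. So $\Phi$ is meromorphic and Lemma 5 applies. A reflexive sheaf on a surface is locally free.

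**Step 1: regularized energies.** Substitute a power of $w$ for $w$ and shrink $W$. Then $Y$ is a union of graphs $z=p_j(w)$, disjoint for $w\ne0$. For a large integer $l$, the tubes
$$|\zeta|\le1,\qquad\zeta=(z-p_j(w))/w^l,\qquad w\in W^*,$$
are disjoint and lie in $|z|<\frac12$.

On each tube $\mathcal F$ is trivial, and its flag splits over $W^*$. By Lemma 3(3), each tube carries a single model $(e_i,\alpha_i,k)$, with defining function $\zeta$, for which $T(k,h)$ is locally integrable. For a cutoff $\chi(|\zeta|)$, let $h^\chi$ be $ke^{\chi s}$ in the tubes and $h$ elsewhere.

For $\beta\in[-\frac12,\frac12)$ choose $m_i\in\{0,-1\}$ so that $b_i=\alpha_i+\beta+m_i\in[-\frac12,\frac12)$. Then
$$\int_{-1/2}^{1/2}b_i\,d\beta=0.\tag{9}$$
Let $E^\beta$ be the extension of $E$ to $\bar D\times W^*$ defined by the frames $\zeta^{m_i}e_i$. It equals $\mathcal F$ for $\beta$ in an interval of length $c>0$.

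Choose a real $\kappa\in C_c^\infty(D)$ equal to $1$ on $D_{1/2}$, and consider the metric $|f|^{2\beta\kappa(z)}h^\chi$. In the frames
$$(f/\zeta)^{-\beta}\zeta^{m_i}e_i,\tag{10}$$
defined locally in $w$, it equals $\operatorname{diag}(|\zeta|^{2b_i})$ near $\zeta=0$. For small $\eta$, smooth it on $|\zeta|\le\eta$ by replacing $|\zeta|$ with $\eta\,\varrho(\zeta/\eta)$. Here $\varrho>0$ is a fixed smooth function equal to $|\cdot|$ outside $D$.

Let $M_\eta(w)$ be the functional $M$ of this smooth metric on $E^\beta$. Put $\lambda=\log(1/\eta)$ and
$$U^\chi_\beta=M_\eta-\pi\lambda\sum_{\text{tubes}}\sum_ib_i^2,\qquad U^\chi=\int_{-1/2}^{1/2}U^\chi_\beta\,d\beta.$$
By (5) and the diagonal case of (3), $U^\chi_\beta$ is independent of small $\eta$.

In the smoothing region the metric depends on $\zeta$ alone, so $q=0$ there. The twist changes $q$ only for $|z|\ge\frac12$, and by a bounded amount. Apply Lemma 2 to each $E^\beta$, integrate in $\beta$, and discard the nonnegative terms $\mathcal E$ belonging to $E^\beta\ne\mathcal F$. We obtain
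$$\Delta_wU^\chi+c\,\mathcal E\le\int_Dq(h^\chi)\,dA+C.\tag{11}$$

**Step 2: $U^\chi\ge0$.** Fix $w$. By (6), $M_\eta$ is at least the sum of the functionals of the discs $|\zeta|\le1$. Consider one such disc, with $\alpha_1\ge\dots\ge\alpha_r$.

In the frame $e_i$, factor the boundary value of $h$ as $g^*g$. Multiplying $g$ on the left by a constant unitary matrix, we may assume that $g(0)$ is upper triangular. Then
$$g_\beta=\operatorname{diag}(\zeta^{-m_i})\,g\,\operatorname{diag}(\zeta^{m_i})$$
is holomorphic and invertible on the disc, and $g_\beta^*g_\beta$ is the flat filling in the frame (10). After a permutation of the indices, $g_\beta(0)$ is triangular with diagonal entries $g_{ii}(0)$.

Put $c_i=\log|g_{ii}(0)|^2$. These numbers do not depend on $\beta$. By Weyl's inequalities, the logarithms of the singular values of a matrix majorize the logarithms of the moduli of its eigenvalues. Apply this to $g_\beta(0)\operatorname{diag}(\eta^{-b_i})$. On $|\zeta|=\eta$, the distance between the metric and its filling is then at least
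$$\Big(\sum_i(2b_i\lambda+c_i)^2\Big)^{1/2}-O(\eta).$$
On $|\zeta|=1$ the distance is zero. The annulus between the two circles has capacity $2\pi/\lambda$. By (6), the functional of this disc is at least
$$\frac\pi{4\lambda}\sum_i(2b_i\lambda+c_i)^2-o(1)\ \ge\ \pi\lambda\sum_ib_i^2+\pi\sum_ib_ic_i-o(1).$$
Let $\eta\to0$. We get $U_\beta^\chi\ge\pi\sum_{\text{tubes}}\sum_ib_ic_i$. Now (9) gives $U^\chi\ge0$.

**Step 3: removing the cutoff.** Fix $\chi$ and put
$$U=U^\chi+\sum_{\text{tubes}}\big(J(k,h)-J(k,h^\chi)\big)\in L^1_{\rm loc}(W^*).$$
By (5) and Lemma 3(2), $U=\lim_jU^{\chi_j}\ge0$ almost everywhere. By (11) and Lemma 4(2),
$$\Delta_wU+c\,\mathcal E\le\int_Dq_+(h)\,dA+C.$$
The right side is integrable across $w=0$. By (P2), so is $\mathcal E$. This proves local freeness at $p$.

**Step 4: the general case.** Suppose that a smooth point $p$ of $Y$ is an isolated non-tame point, and let $z$ define $Y$ near $p$. The metric $|z|^{-2\gamma}h$ has the same curvature and the same tame points as $h$. So every $\mathcal F_\gamma$ is locally free near $p$.

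By the definition of these sheaves, the $\mathcal O_Y$-modules $\mathcal F/\mathcal F_\gamma$ have no sections supported at a point. They are therefore locally free on $Y$, and the flag extends over $p$. Choose a compatible frame. Lemmas 3(3) and 4(1) show that $p$ is tame, a contradiction.

The non-tame points thus form a closed countable subset of $Y_{\rm reg}$ without isolated points. By Baire's theorem this set is empty. Steps 1–3 now apply at the singular points. ∎

**Proposition 7.** *Let $Y$ be a hypersurface. Suppose that in every small box:*

- *(S) holds;*
- *for each framing, the set where $E_w$ is trivial and the matrix $\Phi$ are measurable;*
- *for almost every coordinate disc $L\subset W$, the restriction to $D\times L$ satisfies the hypotheses of Proposition 6.*

*Then $\mathcal F$ is coherent and reflexive.*

*Proof.* Over almost every $L$, Proposition 6 gives a holomorphic family of bundles. By Lemma 3(1) it agrees almost everywhere with $(E_w)$. By §3.2, either no member is trivial, or almost every member is trivial and $\Phi$ is meromorphic over $L$. Fubini's theorem, applied in each coordinate, shows that the set of $w$ with $E_w$ trivial has either zero or full measure.

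Fix $w$ with $E_w$ locally free. The invertible holomorphic matrices $g(z)$ on a fixed annulus for which the framing $\mathbf ug$ makes $E_w$ trivial form a nonempty open set. Using a countable dense family of such $g$, we find one framing for which the trivial set has positive measure, hence full measure.

Shiffman's theorem [Sh2] states that a measurable function on a polydisc agrees almost everywhere with a meromorphic function if this is true on almost every coordinate disc. Apply it to the entries of $\Phi$ in the variables $(1/z,w)$, and use Lemma 5. ∎

## 7. Proof of Theorem B

The idea is to restrict the bundle to the curves $w^N=a^Nz$. They meet $Y$ only where the bundle is already defined. Their energy grows at most linearly in $N$, and this bounds certain Toeplitz determinants.

**Proposition 8.** *Let $Y=\{z=0\}$ in coordinates $(z,w,w')\in\bar D\times\bar D\times\bar D^{n-2}$. Suppose $(E,h)$ is smooth near $\{z\ne0\}\cup\{w=0\}$ and satisfies (C). Then the points of $Y\cap D^n$ are tame outside a nowhere dense analytic subset.*

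*Proof.* Choose a framing whose restriction to $w=0$ extends to a frame for $|z|\le1$. Alter $h$ in $|z|>\frac12$ so that the framing is orthonormal near $|z|=1$. For $|w|$ small, the glued bundles on $\mathbb P^1$ are trivial and $\Phi$ is holomorphic. Fix $w'$ for now, and write
$$\Phi=\sum_{j\ge0}\Phi_j(z)w^j.$$
Here $\Phi_0=I$, and the other $\Phi_j$ contain only negative powers of $z$. Put
$$C_0=\frac1\pi M(h|_{w=0})+\frac2{\pi^2}\int_{D^2}\log\frac1{|w|}\;q_+\,dV.$$
By (C) and smoothness near $w=0$, this is a locally integrable function of $w'$.

**Step 1: Jensen's formula.** Pull back by $(y,a)\mapsto(z,w)=(y^N,ay)$. This gives a smooth framed family of $y$-discs over $|a|\le1$. At $a=0$ we have $\Gamma_0=0$ and $M(0)=N\,M(h|_{w=0})$. Normalize $\Omega$ by $\tau(0)=1$.

Apply Jensen's formula to $\pi\log\|\Omega\|^2+M$, using Lemma 2. We have $M\ge0$ and $|a|\ge|w|$, and the map is at most $N$-to-one off $y=0$. Hence
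$$\frac1{2\pi}\int_0^{2\pi}\log\|\Omega(e^{i\vartheta})\|^2d\vartheta\le C_0N.\tag{12}$$

**Step 2: a Gram determinant.** Let $\Lambda_a$ multiply $y^{Nj+m}$ by $a^m$, for $j\in\mathbb Z$ and $0\le m<N$. It preserves $H_\pm$ and commutes with $y^N$. The operator $S_a=\Lambda_a^{-1}(ay)\Lambda_a$ sends $y^{Nj+m}$ to $y^{Nj+m+1}$, with an extra factor $a^N$ when $m=N-1$. In particular $S_a^N=a^Ny^N$. Therefore
$$B_a=\Lambda_a^{-1}\Phi(y^N,ay)\Lambda_a=\sum_j\Phi_j(y^N)S_a^j$$
is holomorphic near $a=0$.

Identify $y^{Nj+m}$ with $z^jw^m$, and let $[\cdot]_N$ denote truncation modulo $w^N$. Then $B_0v=[\Phi v]_N$, and $P_+B_0$ is unipotent on $H_+$. For small $a$ we have $H_a=\Phi(y^N,ay)H_+$. It follows that
$$\widehat\Gamma_a:=\Lambda_a^{-1}\Gamma_a\Lambda_a=P_-B_a\,(P_+B_a|_{H_+})^{-1}$$
is holomorphic near $0$. For a vector polynomial $p(w)$ of degree less than $N$, we have $P_+B_0p=p$, and so $p+\widehat\Gamma_0p=[\Phi p]_N$.

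Each minor of $\widehat\Gamma_a$ is the corresponding minor of $\Gamma_a$ times an integer power of $a$. Its product with $\tau$ is therefore holomorphic on the whole disc. On $|a|=1$, that product has the same modulus as the corresponding coordinate of $\Omega$. Apply subharmonicity to the logarithms of finite sums of their squared moduli. By (12),
$$\sum|\text{minors of }\widehat\Gamma_0|^2\le e^{C_0N}.$$

Let $\delta_N$ be the Gram determinant of the $rN$ vectors $[\Phi w^m\mathbf u_i]_N$, $0\le m<N$, with the monomials taken orthonormal. The Cauchy–Binet formula gives $\delta_N\le e^{C_0N}$.

As a function of $w'$, $\log\delta_N$ is plurisubharmonic. By the submean inequality, for every $w'\in D^{n-2}$ there is a finite $C_1$ such that
$$\delta_N\le e^{C_1N}\quad\text{for all }N.\tag{13}$$

**Step 3: meromorphic continuation.** As in Szegő's extremal problem, define Hermitian forms on $\mathbb C^r$ by
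$$Q_N(x)=\min\{\|[\Phi p]_N\|^2:\ p\in\mathbb C^r[w],\ p(0)=x\}.$$
Then $I=Q_1\le Q_2\le\cdots$. The vectors with $m\ge1$ have Gram determinant $\delta_{N-1}$. Taking a Schur complement gives $\delta_N=\delta_{N-1}\det Q_N$. Monotonicity and (13) imply $\det Q_N\le e^{C_1}$, and so $Q_N\le e^{C_1}I$ for all $N$.

Since $[p]_N$ is the $z^0$-coefficient of $[\Phi p]_N$, the minimizers of degree less than $N$ are bounded in the Hardy space $H^2(D)$. Take coefficientwise limits of a subsequence. We obtain a holomorphic matrix $P(w)$ on $D$, with $P(0)=I$, such that $\Phi P$ has square summable coefficients. Thus $\Phi=(\Phi P)P^{-1}$ extends meromorphically to $\{1<|z|\le\infty\}\times D$, with poles only over a discrete set of $w$.

Rothstein's theorem [Ro] states that a holomorphic function on $D^m\times D_\epsilon$ extends meromorphically to $D^m\times D$ if it does so on each disc $\{x\}\times D$. So $\Phi$ is meromorphic jointly in $(z,w,w')$. The dual bundle also satisfies (C), so the same holds for $\Phi^{-1}$. As in Lemma 5, there is a holomorphic $\tau_1(w,w')\not\equiv0$ such that $\tau_1\Phi^{\pm1}$ are holomorphic for $|z|>1$.

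**Step 4: tameness.** Trivialize the glued bundle on $(\mathbb P^1\setminus\{0\})\times D^{n-1}$. In this trivialization, $\tau_1\Phi^{\pm1}$ are entire in $1/z$ for small $|w|$. By logarithmic convexity of domains of convergence, they are entire in $1/z$ for all $|w|<1$.

Hence $\Phi$ is a frame of $E$ on $\{z\ne0,\ \tau_1\ne0\}$. Give it weights zero. The resulting form $T$ is smooth near $w=0$. By Lemma 4(1), every point of $Y$ with $\tau_1\ne0$ is tame. ∎

*Proof of Theorem B.* Let $p$ be a smooth point of $Y$ on a hypersurface component. Join a point of $G$ to $p$ by an embedded real analytic arc in $Y_{\rm reg}$, and complexify the arc to an embedded disc.

A Stein submanifold has a neighbourhood biholomorphic to a neighbourhood of the zero section of its normal bundle [S2]. Apply this first in $Y_{\rm reg}$ and then in $X$. The normal bundles are trivial. After shrinking, we obtain a polydisc as in Proposition 8 that contains $p$.

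Now work near any point of $Y$, and enlarge $Y$ to a hypersurface. The non-tame points lie in a countable union of complex submanifolds of dimension at most $n-2$. In a box, (S) therefore holds. Measurability also holds, because $\mathcal F$ is a vector bundle over an open subset of $W$ of full measure.

By Sard's theorem, almost every surface $D\times L$ meets these submanifolds, and the branch locus of $Y\to W$, in a countable set. By Fubini's theorem, almost every such surface inherits (C) and is tame at its other points of $Y$. Proposition 7 applies. Finally, $\mathcal F=\mathcal O(E)$ on $G$, as noted after Lemma 3. ∎

## 8. Proof of Theorem A

We use two known results.

**Curves** ([Si2, Proposition 3.1]; see also [Si1, §10]). If a Hermitian bundle on $\bar D^*$ has $L^p$ curvature for some $p>1$, then the growth of sections defines a filtered bundle, compatibly with duals. That is, there is a model $k$ with $d(k,h)=o(t)$.

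**$L^2$ extension** [Oh]. Let a Nakano semipositive bundle be given on a bounded pseudoconvex domain in $\mathbb C^n$. Then every $L^2$ holomorphic section over a hyperplane section extends to an $L^2$ holomorphic section over the domain.

**Proposition 9.** *If $n=2$ and $|\Theta|\in L^2_{\rm loc}(X)$, then the non-tame points of a smooth curve $Y$ form a discrete set.*

*Proof.* Work on $\bar D^*\times\bar D$, with $Y=\{z=0\}$. By Fubini's theorem, we may rescale $w$ so that $\Theta$ is also square integrable on $D^*\times\partial D$.

**Step 1: a better metric.** Let $h_0$ be the flat filling on the discs $z=\mathrm{const}$, and write $h=h_0e^\sigma$. We use (7) with $z$ as the parameter.

By (4), $|\sigma|$ is bounded by the Green potential of $|F_{w\bar w}|$. Both vanish on $\partial D$, so
$$\|\partial_\nu\sigma\|_{L^2(\partial D)}\le C\|F_{w\bar w}\|_{L^2(D)}.$$
The right side of (7) is therefore integrable in $z$. By (P2), $\mathcal E\in L^1(D)$ and $\langle M\rangle_t=O(t)$.

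By (6) and Poincaré's inequality, $\int_D\langle d(h_0,h)^2\rangle_t\,dA_w=O(t)$. Divide by $t^2$ and sum over $t=2^j$. For almost every $w$ we get
$$\langle d(h_0,h)\rangle_{2^j}=o(2^j).\tag{14}$$

Since $F^0_{w\bar w}=0$, the Bianchi identity gives
$$\nabla_wF^0_{z\bar w}=0,\qquad\nabla_{\bar w}\nabla_wF^0_{z\bar z}=-[F^0_{z\bar w},F^0_{w\bar z}].$$
Also $F^0_{z\bar z}=F_{z\bar z}$ on $|w|=1$. In a parallel frame on each disc, apply the mean value inequality to the first equation and Green's formula to the second. For $|w|\le\frac12$ this yields
$$|F^0_{z\bar w}|^2+|F^0_{z\bar z}|\le\mu(z):=C\Big(\mathcal E(z)+\int_{\partial D}(1+|\Theta|^2)\,|dw|\Big).$$
The function $\mu$ is smooth on $D^*$ and integrable. Put
$$\varphi=|w|^2+\frac2\pi\int_D\log|z-\xi|\,\mu(\xi)\,dA(\xi).$$

By Cauchy–Schwarz, $h_0e^{-\varphi}$ and $h_0^*e^{-\varphi}$ are Nakano semipositive on $D^*\times D_{1/2}$. By duality, $\log|v|_{h_0}^2+\varphi$ is plurisubharmonic for every holomorphic section $v$ of $E$ or $E^*$.

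The function $\varphi$ is bounded above. Since $\mu\,dA$ has no atoms, $e^{-\varphi}$ lies in $L^p$ for every finite $p$, and $\langle|\varphi|\rangle_t=o(t)$.

**Step 2: sections with exact growth.** For a nonzero holomorphic section $v$ of $E$ or $E^*$ on $D^*\times D_{1/2}$, put
$$\nu(v)=\sup\{\gamma:\ |v|_{h_0}e^{\varphi/2}|z|^{-\gamma}\text{ is locally bounded on }D\times D_{1/2}\}.$$
Call $v$ *moderate* if $\nu(v)>-\infty$. In that case $\nu(v)$ is, up to a shift, the generic Lelong number of a plurisubharmonic function along $z=0$. So the supremum is finite and attained, and
$$\nu(fv)=\operatorname{ord}_zf+\nu(v),\qquad\nu(v+v')\ge\min(\nu(v),\nu(v')).$$
Since $e^{-\varphi}$ lies in every $L^p$, the pairing of moderate sections $v^*$ of $E^*$ and $v$ of $E$ is meromorphic, with order at least $\nu(v^*)+\nu(v)$.

Choose $w_0\in D_{1/2}$ such that (14) holds and $\Theta$ is $L^2$ on the disc $w=w_0$. On this disc take the model $(e_i,\alpha_i)$ given by the result on curves, with dual frame $e^i$. By (14) and (P1),
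$$|e_i|^2_{h_0}\le Ce^{-\varphi}|z|^{2\alpha_i},\qquad|e^i|^2_{h_0}\le Ce^{-\varphi}|z|^{-2\alpha_i}.$$
For $\epsilon>0$, the section $e_i$ is thus $L^2$ for the Nakano semipositive metric $h_0e^{-\varphi}|z|^{-2\alpha_i-2+2\epsilon}$. Extend it to an $L^2$ section $v_i$ on $D^*\times D_{1/2}$.

Apply the submean inequality to $|v_i|_{h_0}^2e^\varphi$ on bidiscs with $z$-radius $|z|/2$ and fixed $w$-radius. It gives $\nu(v_i)\ge\alpha_i-\epsilon$. In the same way, $e^i$ extends to $v^i$ with $\nu(v^i)\ge-\alpha_i-\epsilon$.

The $v^i$ are generically a frame. Pairing with them shows that any $r+1$ moderate sections of $E$ are dependent over $\mathcal O(D\times D_{1/2})$. On the other hand, sections whose values of $\nu$ are distinct modulo $\mathbb Z$ are independent. So $\nu$ takes at most $r$ finite values modulo $\mathbb Z$ on $E$, and likewise on $E^*$. For small $\epsilon$ we conclude that
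$$\nu(v_i)\ge\alpha_i,\qquad\nu(v^i)\ge-\alpha_i.$$

**Step 3: tameness.** The entries of the matrix $P_{ji}=v^j(v_i)$ have order at least $\alpha_i-\alpha_j>-1$. So $P$ is holomorphic across $z=0$, and it is locally bounded with respect to $k=\operatorname{diag}(|z|^{2\alpha_i})$. Since $P=I$ on $w=w_0$, the zeros of $\det P(0,\cdot)$ are discrete.

Near any other point of $Y$, the matrix $P^{-1}$ is also bounded with respect to $k$. There $(v_i)$ is a frame, and its dual frame satisfies the same bounds as $(v^i)$. For the model $(v_i,\alpha_i)$ this gives $d(k,h_0)\le C(1+|\varphi|)$.

Now (14), the first inequality of (4), and (P1) give, for almost every $w$,
$$\sup_zd(k,h)\le C\big(1+\|\Theta(\cdot,w)\|_{L^2(D)}\big).$$
The right side is square integrable in $w$. Integrate the second inequality of (4) against $\chi_j$ and let $j\to\infty$. This shows that $T_{z\bar z}$ is locally integrable. Integrating its analogue in the $w$-direction against a test function of $w$ does the same for $T_{w\bar w}$. Thus the point is tame. ∎

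*Proof of Theorem A.* Enlarge $Y$ locally to a hypersurface, and take a box. We check the three hypotheses of Proposition 7.

For almost every $w$, the curvature is $L^2$ on the vertical disc. The result on curves and the proof of Lemma 3(1) show that $E_w$ is locally free. Holomorphic sections satisfy $\Delta_z\log^+|v|^2\ge-|F_{z\bar z}|$. By (P1), $E_w$ is therefore the sheaf of locally bounded sections.

Now work near a point where $Y$ is a graph over $W$. If $\log^+|v|$ is negligible, Fatou's lemma gives the hypothesis of (P1) on almost every disc. So $v\in E_w$ for almost every $w$. Conversely, if $v\in E_w$ for almost every $w$, then (P1) gives $\log^+|v|\le C(1+\|\Theta(\cdot,w)\|_2)$, which is negligible. This proves (S).

For measurability, consider pairs $(w,v)$, where $v$ is a bounded holomorphic section on the punctured sphere over $w$, recorded by its Taylor coefficients at $\infty$. By Montel's theorem these pairs form a $\sigma$-compact set. A bundle on $\mathbb P^1$ is trivial exactly when evaluation of global sections at $\infty$ is bijective. The columns of $\Phi$ are then the preimages of the $\mathbf u_i$. Projections of $\sigma$-compact sets are $\sigma$-compact, so the trivial set and $\Phi$ are measurable.

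Finally, the curvature is locally $L^2$ on almost every surface $D\times L$. By Proposition 9, these surfaces satisfy the hypotheses of Proposition 6. Proposition 7 shows that $\mathcal F$ is coherent and reflexive. Its agreement with smooth extensions was noted after Lemma 3. ∎
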